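# Exact constants for functional estimation on large alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading constant of the minimax risk in four classical problems where $n$ samples are drawn from an unknown distribution on $k$ symbols. For Shannon entropy, the minimax mean squared error is
$$(1+o(1))\Big[\Big(\frac{\beta_H\,k}{n\log k}\Big)^2+\frac{\log^2k}{4n}\Big]$$
whenever $n\gg k/\log k$, where $\beta_H\approx0.227$ is a Bernstein-type constant. For the support size, the minimax normalized error is $\frac12\exp(-(2+o(1))\sqrt{n\log k/k})$ when $k/\log k\lesssim n\ll k\log k$. This closes the gap between the exponents $1.579$ and $3.844$ of Wu and Yang. For the $\ell_1$ distance to uniformity and for the sorted distribution, the constants are Bernstein's constant and $\pi/2$. One threshold explains all four results: a function of the probability $p$ can be estimated exactly to the extent that it is bandlimited in $\sqrt p$, with cutoff frequency $2\sqrt{n\log k}$.

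## 1 Introduction

Many properties of a distribution on $k$ symbols can be estimated from far fewer than $k$ samples. The orders of the minimax errors are known:

- Entropy: $\Theta(\frac{k}{n\log k}+\frac{\log k}{\sqrt n})$ for $n\gtrsim k/\log k$ [VV11a, VV11b, JVHW15, WY16].
- Support size divided by $k$: $\exp(-\Theta(\sqrt{n\log k/k}))$ for $k/\log k\ll n\ll k\log k$ [WY19].
- Distance to uniformity, and the sorted distribution, in $\ell_1$: $\Theta(\sqrt{k/(n\log k)})$ for $k/\log k\lesssim n\le k^{1+o(1)}$ [VV11b, JHW18, HJW18].

To our knowledge, the leading constant was not known in any of these problems. For the support size the missing constant is in the exponent, so even the order of the error was undetermined. The bounds of [WY19] place it between $1.579$ and $\sqrt2e\approx3.844$.

Our starting point is the treatment of smooth functions of Poisson means by Kang, Polyanskiy and Teh [KPT26]. For means in a fixed interval, they track the cost of estimating a polynomial as a function of its degree, and replace the target by a polynomial of the largest affordable degree. Their lower bound uses Hahn–Banach duality to turn the approximation error into two priors with matching moments. There, as in the polynomial methods cited above, the degree that can be estimated and the degree that must be matched agree only up to a constant factor.

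We show that this factor disappears when the interval is long. On $[0,\Lambda]$ with $\Lambda\ge\log^3k$, the critical degree is $\sqrt{\Lambda\log k}$. Near the origin, polynomials of this degree in the Poisson mean $\theta$ behave like bandlimited functions of $\sqrt\theta$ with frequency $2\sqrt{\log k}$, whatever the value of $\Lambda$.

**Contributions.**

1. *Entropy.* We find the minimax risk up to a factor $1+o(1)$ in the whole range where consistent estimation is possible (Theorem 1).
2. *Support size.* The optimal exponent is $2$. The sample complexity for error $\varepsilon k$ is $(1+o(1))\frac{k}{4\log k}\log^2\frac1{2\varepsilon}$, including for fixed $\varepsilon$ (Theorem 2).
3. *Two $\ell_1$ problems.* We find the exact constants for the distance to uniformity and for the sorted distribution (Theorem 3).
4. *General additive functionals.* At $n\sim\rho k/\log k$, the minimax error converges to the value of a weighted approximation problem (Theorem 4).

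**Where the cutoff comes from.** For complex $\theta$,
$$|\theta|-\operatorname{Re}\theta=2(\operatorname{Im}\sqrt\theta)^2. \tag{1}$$
So the mean of a bounded statistic of a Poisson count grows at most like $e^{2y^2}$, where $y=|\operatorname{Im}\sqrt\theta|$. A wave $\cos(s\sqrt\theta)$ grows like $e^{sy}$. Estimating it therefore amplifies the noise by about $\max_ye^{sy-2y^2}=e^{s^2/8}$. Averaging over the symbols reduces the noise by $\sqrt k$, and the two effects balance at $s=2\sqrt{\log k}$. Lemmas 3 and 7 make the two sides of this statement rigorous.

**Paper organization.** Section 2 states the results and Section 3 collects background. Lower bounds are proved in Section 4 and upper bounds in Section 5.

## 2 Main results

### 2.1 Estimation task

We observe $n$ i.i.d. samples from $P=(p_i)$. Unless stated otherwise, $P$ ranges over all distributions on $\{1,\dots,k\}$. Logarithms are natural, and limits are taken as $k\to\infty$ with $n=n(k)$. Throughout,
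$$\ell=\log k,\qquad \tau=2\sqrt{n\ell/k}.$$

**Definition 1 (Minimax error).** For a functional $\Phi$, let
$$R_\Phi=\inf_{\hat T}\sup_P\big(\mathbb E_P(\hat T-\Phi(P))^2\big)^{1/2}.$$

**Definition 2 (Bandlimited functions).** Let $\mathcal B_t$ be the set of entire functions $G$, real on $\mathbb R$, such that $|G(z)|\le C(1+|z|)^me^{t|\operatorname{Im}z|}$ for some $C,m$. For $f:\mathbb R\to\mathbb R$, let $\operatorname{dist}(f)=\inf_{G\in\mathcal B_1}\|f-G\|_\infty$. Set
$$\beta_*=\operatorname{dist}(|y|),\qquad \beta_H=\tfrac14\operatorname{dist}(y^2\log y^2).$$

The number $\beta_*=0.28016\ldots$ is Bernstein's constant [VC85, Lub07]. Remark 2 identifies $\beta_H$ with a known constant of polynomial approximation, whose numerical value is about $0.227$. Neither numerical value is used in the proofs.

### 2.2 Risk bounds

**Theorem 1 (Entropy).** Let $H(P)=-\sum_ip_i\log p_i$. If $n\log k/k\to\infty$, then
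$$R_H^2=(1+o(1))\left[\Big(\frac{\beta_H\,k}{n\log k}\Big)^2+\frac{\log^2k}{4n}\right].$$

**Theorem 2 (Support size).** Let $P$ range over the distributions on $\mathbb N$ whose nonzero masses are at least $1/k$, and let $S(P)=\frac1k\#\{i:p_i>0\}$. If $k/\log k\lesssim n=o(k\log k)$, then
$$R_S=\frac12\exp\Big(-(2+o(1))\sqrt{\frac{n\log k}{k}}\Big).$$

**Theorem 3 ($\ell_1$ problems).** Suppose that $n\log k/k\to\infty$ and $n\le k^{1+o(1)}$.

(a) For $V(P)=\sum_i|p_i-1/k|$,
$$R_V=(\beta_*+o(1))\sqrt{\frac{k}{n\log k}}.$$

(b) With $p_{(1)}\ge\dots\ge p_{(k)}$ denoting the sorted masses, and $\hat q$ ranging over $\mathbb R^k$-valued estimators,
$$\inf_{\hat q}\sup_P\mathbb E_P\sum_i|\hat q_i-p_{(i)}|=\Big(\frac\pi2+o(1)\Big)\sqrt{\frac{k}{n\log k}}.$$

Minimax errors are nonincreasing in $n$. The theorems therefore give the number of samples needed for error $\varepsilon$, up to a factor $1+o(1)$:

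| Problem | Sample complexity | Range |
|---|---|---|
| Entropy | $\beta_H\,k/(\varepsilon\log k)$ | $\log^3k/k\ll\varepsilon\ll1$ |
| Support size | $k\log^2(1/(2\varepsilon))/(4\log k)$ | $k^{-o(1)}\le\varepsilon\le\frac12-\Omega(1)$ |
| Distance to uniformity | $\beta_*^2\,k/(\varepsilon^2\log k)$ | $k^{-o(1)}\le\varepsilon\ll1$ |
| Sorted distribution | $\pi^2k/(4\varepsilon^2\log k)$ | $k^{-o(1)}\le\varepsilon\ll1$ |

### 2.3 Generalization to additive functionals

Call $\varphi:[0,\infty)\to\mathbb R$ *admissible* if $\varphi(u)=c\,u\log u+\varphi_0(u)$, where $c\in\mathbb R$, $\varphi_0$ is continuous, and $\varphi_0(u)=o(u)$ as $u\to\infty$. Define
$$\Phi_\varphi(P)=\frac1k\sum_{i=1}^k\varphi(kp_i),$$
$$A_t(\varphi)=\inf\big\{a+b:\ a,b\ge0,\ G\in\mathcal B_t,\ |\varphi(x^2)-G(x)|\le a+bx^2\text{ on }\mathbb R\big\}.$$
For example, $u\log u$ gives $\log k-H$, and $2(1-u)_+$ gives $V$. The functions $u^\alpha$ with $0<\alpha<1$ give the normalized power sums.

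**Theorem 4 (Critical sample size).** Let $\varphi$ be admissible and $n\log k/k\to\rho\in(0,\infty)$. Then
$$R_{\Phi_\varphi}\to A_{2\sqrt\rho}(\varphi).$$
The limit is zero if and only if $x\mapsto\varphi(x^2)$ extends to a member of $\mathcal B_{2\sqrt\rho}$.

**Remark 1.** Theorem 4 covers entropy at constant accuracy, which Theorem 1 excludes. We do not determine the support size exponent at $n\asymp k\log k$, and we do not quantify the $o(1)$ terms.

### 2.4 Related work

**The polynomial method.** Pairing best polynomial approximation with moment matching goes back to [LNS99]. Cai and Low [CL11] used it to find an exact constant, involving $\beta_*$, for the $\ell_1$ norm of a Gaussian mean with bounded coordinates. It was developed for discrete distributions in [JVHW15, WY16, WY19, JHW18, HJW18] and for empirical Bayes in [KPT26, CW26].

The bounds of [WY16, WY19] work on intervals of length $\Lambda\asymp\log k$ with degree $L\asymp\Lambda$. We need the regime $\sqrt\Lambda\ll L\ll\Lambda$, whose analogue for Gaussian mixtures appears in [MWY25]. Our support size priors are those of [WY19], placed on a longer interval.

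**Duality.** Valiant and Valiant [VV11b] showed by linear programming duality that linear estimators are nearly optimal, without evaluating the leading constants. Polyanskiy and Wu [PW19] characterize minimax risks up to constant factors by a modulus of continuity. Two of our devices have precedents in [PSW17, PW19]: bounding estimators by complex analysis, and adding a common diffuse component to both priors to control their Hellinger distance. The harmonic-number statistic in Section 5.2 is a standard bias correction for entropy [Gra03].

### 2.5 Notation

In all proofs, $\tau$ is bounded away from zero. A number $\delta\in(0,1/8)$ is held fixed as $k\to\infty$ and sent to $0$ at the end. Constants $C$ may depend on $\delta$ and on a fixed admissible $\varphi$. We write $\operatorname{sd}$ for standard deviation and $\|\cdot\|_\infty$ for the supremum over $\mathbb R$.

## 3 Preliminaries

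### 3.1 Bandlimited functions

We use three classical facts.

**(F1)** A real tempered distribution belongs to $\mathcal B_t$ if and only if its Fourier transform is supported in $[-t,t]$ (Paley–Wiener–Schwartz). If $G\in\mathcal B_t$ is bounded on $\mathbb R$, then $|G(z)|\le\|G\|_\infty e^{t|\operatorname{Im}z|}$ [Boa54, Theorem 6.2.4].

**(F2)** Fix a real even Schwartz function $\kappa$ whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. Put $\kappa_t(x)=t\kappa(tx)$. If $f^{(m-1)}$ is Lipschitz, then $f*\kappa_t\in\mathcal B_t$, and Taylor's formula gives $\|f-f*\kappa_t\|_\infty\le C_mt^{-m}\|f^{(m)}\|_\infty$.

**(F3)** There is a bounded $B_1\in\mathcal B_1$ with $\int|B_1(y)-\mathbf 1\{y>0\}|\,dy=\pi/2$. This is due to Krein; see [Vaa85].

Our cutoff function is $\chi(y)=(\sin y/y)^2\in\mathcal B_2$. It satisfies $0\le\chi(y)\le\min(1,y^{-2})$ and $1-\chi(y)\le\min(1,y^2)$.

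**Lemma 1.** Let $R_j\to\infty$. Let $Q_j$ be real polynomials with $\deg Q_j\le(1+o(1))R_j$ and $|Q_j(y)|\le C(1+|y|)^3$ on $[-R_j,R_j]$. Then a subsequence converges locally uniformly to a member of $\mathcal B_1$.

*Proof.* Let $T_j$ be the quadratic interpolating $Q_j$ at $-1,0,1$. Its coefficients are bounded. Let $M_j$ be the maximum modulus on $[-R_j,R_j]$ of the polynomial $V_j=(Q_j-T_j)/(y^3-y)$.

At points of this interval at distance at least $1/4$ from the nodes, $|V_j|\le C'$. For large $j$, Bernstein's inequality gives $|V_j'|\le2M_j$ on $[-2,2]$. Hence $M_j\le C'+M_j/2$, that is, $M_j\le2C'$.

The Bernstein–Walsh inequality, with $w=z/R_j$, now gives
$$|V_j(z)|\le2C'\,\big|w+\sqrt{w^2-1}\big|^{\deg Q_j}\le2C'e^{|\operatorname{Im}z|+o(1)}$$
uniformly on compact sets. Apply Montel's theorem to $V_j$ and pass to a subsequence along which $T_j$ converges. ∎

To handle the growth of $u\log u$, we use the exponential integral identity
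$$D(\theta):=\theta\int_0^1\frac{1-e^{-\theta v}}{v}\,dv=\theta\log\theta+\gamma\theta+g(\theta),\qquad g(\theta)=\theta\int_\theta^\infty\frac{e^{-v}}v\,dv\in[0,1], \tag{2}$$
where $\gamma$ is Euler's constant. The function $y\mapsto D(y^2)$ has a bounded third derivative on $\mathbb R$. Indeed, it is entire, and the right side of (2) controls it for $|y|\ge1$.

**Lemma 2.** We have $0<\beta_H<\infty$. For admissible $\varphi$:

(i) $\omega(r):=\sup_{u\ge0}|r\varphi(u/r)-\varphi(u)|/(1+u)$ tends to $0$ as $r\to1$.

(ii) $A_t(\varphi)$ is finite and continuous in $t>0$.

(iii) $A_t(\varphi)=0$ if and only if $\varphi(x^2)\in\mathcal B_t$.

*Proof.* By (2) and (F2), $\beta_H<\infty$. If $G_*\in\mathcal B_1$ is within $a$ of $y^2\log y^2$, then
$$t^{-2}G_*(tx)-x^2\log t^2\in\mathcal B_t\quad\text{is within }a/t^2\text{ of }x^2\log x^2. \tag{3}$$
Since $|\varphi_0(u)|\le C(1+u)$, it follows that $A_t(\varphi)<\infty$.

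For (i), the term $u\log u$ contributes at most $|c\log r|$. For $\varphi_0$, use uniform continuity on compact sets and $\varphi_0(u)=o(u)$.

For (ii), replacing $G(x)$ by $rG(x/\sqrt r)$ gives $A_{t/\sqrt r}\le\max(r,1)A_t+2\omega(r)$ for all $r,t>0$. Continuity follows from (i).

For (iii), if $A_t(\varphi)=0$ then $\varphi(x^2)$ is a limit of members of $\mathcal B_t$ in the sense of tempered distributions, and (F1) applies. The converse is immediate. Since $y^2\log y^2$ is not smooth at $0$, (iii) also gives $\beta_H>0$. ∎

### 3.2 Poisson sampling

For $u\in\mathbb R_+^k$ and $\lambda>0$, the *Poisson experiment* consists of independent counts $N_i\sim\mathrm{Poi}(\lambda u_i)$. Put
$$Z=\frac1k\sum_iu_i,\qquad P_u=\frac{u}{kZ}.$$
The counts are those of $M\sim\mathrm{Poi}(\lambda kZ)$ independent draws from $P_u$. Chernoff's bound for $M$ gives two reductions, each of which fails with probability at most $e^{-c_\delta n}$.

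**(P1)** If $\lambda=(1+\delta)n/k$ and $Z\ge1-\delta/4$, then the counts yield $n$ i.i.d. samples from $P_u$: order the draws at random and keep the first $n$.

**(P2)** If $\lambda=(1-\delta)n/k$ and $u_i=kp_i$, then $n$ samples from $P$ yield the counts: draw $M$ and keep the first $M$ samples.

All our targets have range $O(\ell)$. On failure we output any value in the range, which adds $O(\ell^2e^{-c_\delta n})$ to the risk. This is negligible in every theorem. Auxiliary randomness can be averaged out by Jensen's inequality.

## 4 Proofs for lower bounds

### 4.1 General lower bound proof setup

The first lemma is the sharp form of moment matching on a long interval.

**Lemma 3.** Let $1\le L\le\Lambda$. If two distributions $\pi_\pm$ on $[0,\Lambda]$ have the same first $L$ moments, then their Poisson mixtures $f_\pm$ satisfy
$$\|f_+-f_-\|_1\le\frac{4\Lambda}L\exp\Big(-\frac{L^2}{2\Lambda}+\frac{L^4}{\Lambda^3}\Big).$$

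*Proof.* Let $s_j$ be the sign of $f_+(j)-f_-(j)$, and let $q(\theta)=\sum_js_je^{-\theta}\theta^j/j!$. Then $\|f_+-f_-\|_1=\int q\,d(\pi_+-\pi_-)$. This is at most twice the error of best uniform approximation of $q$ on $[0,\Lambda]$ by polynomials of degree $L$.

The Bernstein ellipse of $[0,\Lambda]$ with parameter $e^h$ is $\{\Lambda\sin^2\frac{\alpha+ih}2:\alpha\in\mathbb R\}$. On it, $|\operatorname{Im}\sqrt\theta|\le\sqrt\Lambda\sinh(h/2)$. By (1),
$$|q(\theta)|\le e^{|\theta|-\operatorname{Re}\theta}\le e^{\Lambda(\cosh h-1)}.$$
A function analytic and bounded by $M$ inside this ellipse has approximation error at most $2Me^{-Lh}/(e^h-1)$ [Tre13, Theorem 8.2]. Take $h=L/\Lambda\le1$, and use $e^h-1\ge h$ and $\cosh h-1\le h^2/2+h^4$. ∎

For the rest of Section 4, $\Lambda$ satisfies $\ell^3\le\Lambda\le k^{o(1)}$, and
$$\lambda=\frac{(1+\delta)n}k,\qquad U=\frac\Lambda\lambda,\qquad L=\big\lceil\sqrt{(1+\delta)\Lambda\ell}\,\big\rceil,\qquad \eta=k^{-\delta/4}.$$
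Then $U\le k^{o(1)}$, and
$$t:=2L/\sqrt U=(1+\delta+o(1))\tau. \tag{4}$$

With these parameters, Lemma 3 gives a distance of $k^{-(1+\delta)/2+o(1)}$ per symbol. This is too large to sum over $k$ symbols. The next lemma allows us to sum its square.

**Lemma 4.** Let $\nu_\pm$ be distributions on $[0,U]$ with the same first $L$ moments. Let $b_0\in\{0,1\}$ satisfy $\lambda b_0=o(\ell)$. Let $\nu_0$ be uniform on $\{b_0+j/\lambda:j=0,\dots,\lfloor9\Lambda\rfloor\}$, and put
$$\tilde\nu_\pm=(1-\eta)\nu_\pm+\eta\nu_0.$$
Let $g_\pm$ be the law of $N\sim\mathrm{Poi}(\lambda u)$ when $u\sim\tilde\nu_\pm$. Then $\mathrm{TV}(g_+^{\otimes k},g_-^{\otimes k})\to0$.

*Proof.* Let $f_\pm,f_0$ be the mixtures corresponding to $\nu_\pm,\nu_0$. For $j\le9\Lambda$, the atom $b_0+j/\lambda$ alone gives
$$f_0(j)\ge\frac{e^{-\lambda b_0}}{9\Lambda+1}\cdot\frac{e^{-j}j^j}{j!}\ge k^{-o(1)}.$$
Therefore
$$\sum_j\big(\sqrt{g_+(j)}-\sqrt{g_-(j)}\big)^2\overset{(a)}\le\frac{\|f_+-f_-\|_1^2}{\eta\min_{j\le9\Lambda}f_0(j)}+\sum_{j>9\Lambda}|f_+(j)-f_-(j)|\overset{(b)}\le k^{-1-3\delta/4+o(1)}+2e^{-7\Lambda}.$$
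Here (a) uses $(\sqrt x-\sqrt y)^2\le\min\{(x-y)^2/(x+y),\,|x-y|\}$, and (b) uses Lemma 3 and Chernoff's bound. The right side is $o(1/k)$, and squared Hellinger distance is subadditive over products. ∎

**Lemma 5.** Let $\Pi_\pm$ be priors on $u$ under which the laws of the counts have total variation distance $o(1)$. Suppose that, with $\Pi_\pm$-probability $1-o(1)$, we have $Z\ge1-\delta/4$, the distribution $P_u$ belongs to the model, and $|\Phi(P_u)-c_\pm|\le r$. Then
$$\inf_{\hat T}\sup_P\mathbb E_P|\hat T-\Phi(P)|\ge(\tfrac12-o(1))\,|c_+-c_-|-r.$$

*Proof.* Condition each prior on the stated event. By (P1), the resulting laws $Q_\pm$ of an $n$-sample have total variation distance $o(1)$. For any $\hat T$,
$$\mathbb E_{Q_+}|\hat T-c_+|+\mathbb E_{Q_-}|\hat T-c_-|\ge|c_+-c_-|\,(1-\mathrm{TV}(Q_+,Q_-)).\qquad∎$$

For continuous $\varphi$, which may depend on $k$, define
$$E(\varphi)=\min\{a+b:\ a,b\ge0,\ \deg p\le L,\ |\varphi(u)-p(u)|\le a+bu\text{ on }[0,U]\}.$$

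**Lemma 6.** There are distributions $\nu_\pm$ on $[0,U]$ with the same first $L$ moments, mean at most $1$, and $\int\varphi\,d(\nu_+-\nu_-)=2E(\varphi)$. Moreover,
$$\inf_{\hat T}\sup_P\mathbb E_P|\hat T-\Phi_\varphi(P)|\ge(1-o(1))E(\varphi)-r_1-r_2,$$
where
$$r_1=\sup_{u:\,|Z-1|\le10\eta U}\Big|\Phi_\varphi(P_u)-\frac1k\sum_i\varphi(u_i)\Big|,\qquad r_2=k^{-1/3}\max_{[0,9U]}|\varphi|.$$

*Proof.* The quantity $\inf\{a+b:a,b\ge0,\ |f(u)|\le a+bu\}$ is a norm on $C[0,U]$, equivalent to the supremum norm. By the Hahn–Banach and Riesz theorems, there is a signed measure $\Delta$ of dual norm at most $1$ that annihilates polynomials of degree at most $L$ and has $\int\varphi\,d\Delta=E(\varphi)$.

The bound on the dual norm gives $\int d|\Delta|\le1$ and $\int u\,d|\Delta|\le1$. So the Jordan parts $\Delta^\pm$ have equal masses and equal first moments, all at most $1/2$. Let $\nu_\pm$ be $2\Delta^\pm$ with the missing mass placed at $0$.

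Apply Lemma 4 with $b_0=0$. The measures $\tilde\nu_\pm$ are supported in $[0,9U]$ and have a common mean $\mu\le1+9\eta U$. Draw $u_1,\dots,u_{k-1}$ independently from $\tilde\nu_\pm$, and set $u_k=(k-(k-1)\mu)_+$.

Then $1\le\mathbb EZ\le1+9\eta U$ and $\operatorname{sd}(Z)\le9U/\sqrt k$. By Chebyshev's inequality, with probability $1-o(1)$ we have $|Z-1|\le10\eta U=o(1)$, and $\frac1k\sum_i\varphi(u_i)$ is within $r_2$ of its mean $c_\pm$. Finally, $c_+-c_-=2(1-\frac1k)(1-\eta)E(\varphi)$. Apply Lemma 5. ∎

For admissible $\varphi$ we have $|\Phi_\varphi|\le C\ell$ and $|Z\Phi_\varphi(P_u)-\frac1k\sum_i\varphi(u_i)|\le\omega(Z)(1+Z)$. Hence
$$r_1\le C\ell\eta U+3\sup_{|r-1|\le10\eta U}\omega(r). \tag{5}$$
If $\varphi$ is $1$-Lipschitz, then $r_1\le10\eta U$.

In the applications below, $p,a,b$ attain $E(\varphi)$. To bound the lower limit of a rescaled $E(\varphi)$, we pass to a subsequence that attains it and along which the rescaled $a,b$ converge. If the lower limit is infinite, there is nothing to prove.

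### 4.2 Additive functionals

*Proof of Theorem 4 (lower bound).* Take $\Lambda=\ell^3$. By (5) and Lemma 2, $r_1+r_2\to0$.

By (4), $t\to t_0=2(1+\delta)\sqrt\rho$. The polynomials $Q(y)=p(y^2/t^2)$ have degree at most $2L$ and are bounded by $C(1+|y|)^3$ on $[-2L,2L]$. Lemma 1 gives a limit $G\in\mathcal B_1$ with
$$|\varphi(x^2)-G(t_0x)|\le\lim a+x^2\lim b\qquad(x\in\mathbb R).$$
Thus $\liminf E(\varphi)\ge A_{t_0}(\varphi)$. Apply Lemma 6, and let $\delta\to0$ using Lemma 2(ii). ∎

### 4.3 Entropy

*Proof of Theorem 1 (lower bound).* Take $\varphi(u)=u\log u$ and $\Lambda=\ell^3$. The polynomial $Q(y)=t^2p(y^2/t^2)+y^2\log t^2$ satisfies
$$|y^2\log y^2-Q(y)|\le t^2a+by^2\qquad(|y|\le2L).$$
If $t^2(a+b)$ is bounded, then $b\to0$ because $t\to\infty$. So Lemma 1 gives
$$\liminf t^2E(\varphi)\ge4\beta_H. \tag{6}$$
Note that $4/\tau^2=k/(n\ell)$. By passing to subsequences, it suffices to treat two ranges of $n$.

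**Case $n\le k^{3/2}$.** Here $\ell/\sqrt n=o(\tau^{-2})$, so only the first term of the theorem matters. We have $\omega(r)=|\log r|$, $U=O(\ell^4/\tau^2)$ and $|\log U|=O(\ell)$. Therefore
$$r_1+r_2\le C\ell U(\eta+k^{-1/3})=o(\tau^{-2}).$$
Lemma 6, (4) and (6) give the claim.

**Case $n>k^{3/2}$.** We must show that the two terms add. Let $k'=\lceil k/\ell\rceil$. Draw a uniform sign $\pm$. Independently, draw $w$ from a smooth density supported in $[\frac12-\delta,\frac12+\delta]$ with finite Fisher information $I_\delta$.

Give one symbol the weight $u=kw$, and give $k'$ symbols the weight $k(1-w)/k'$. Call the remaining symbols *light*. Draw their weights independently from the measure $\tilde\nu_\pm$ in the proof of Lemma 6. Then $1\le Z\le1+9U=1+o(1)$, and
$$\Phi_\varphi(P_u)=\frac{\psi(w)+Y}Z-\log Z,$$
where
$$\psi(w)=w\log(kw)+(1-w)\log\frac{k(1-w)}{k'},\qquad Y=\frac1k\sum_{\text{light}}u_i\log u_i.$$

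Replace $Y$ and $Z$ by their conditional means given the sign. The mean $\bar Z$ does not depend on the sign. In $L^2$, this changes the target by at most
$$\operatorname{sd}(Y\mid\pm)+C\ell\operatorname{sd}(Z\mid\pm)\le\frac{CU\log n}{\sqrt k}\le\frac{C\ell^3\sqrt k\log n}n=o\Big(\frac{\ell}{\sqrt n}\Big).$$
The new target is $\psi(w)/\bar Z+c_\pm$, with $c_+-c_-=(2-o(1))E(\varphi)$.

The sign and the light counts are independent of $w$ and the other counts. By Lemma 4, the two laws of the light counts have a common part of mass $1-o(1)$. On this common part we use
$$\tfrac12(x-c_+)^2+\tfrac12(x-c_-)^2=\big(x-\tfrac{c_++c_-}2\big)^2+\tfrac14(c_+-c_-)^2.$$
It follows that the Bayes mean squared error for the new target is at least $(1-o(1))(E(\varphi)^2+B)$. Here $B$ is the Bayes mean squared error for estimating $\psi(w)$ from the other counts.

Those counts have Fisher information $\lambda k/(w(1-w))\le4(1+\delta)n/(1-4\delta^2)$, and $\psi'(w)=\log k'+O(1)$. The van Trees inequality [GL95] gives
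$$B\ge\frac{(\mathbb E\psi'(w))^2}{4(1+\delta)n/(1-4\delta^2)+I_\delta}=(1-o(1))\frac{1-4\delta^2}{1+\delta}\cdot\frac{\ell^2}{4n}.$$
Combine this with (P1), (4) and (6), and let $\delta\to0$. ∎

### 4.4 Support size

*Proof of Theorem 2 (lower bound).* Take $\Lambda=\ell^3$. Since $\lambda=o(\ell)$, we have $U\to\infty$.

Chebyshev's formula [Tim63, §2.11] gives the error of best uniform approximation of $1/u$ on $[1,U]$ by polynomials of degree $L-1$. It equals
$$\tfrac12(1+U^{-1/2})^2\zeta^L,\qquad \zeta=\frac{\sqrt U-1}{\sqrt U+1}.$$
By duality, there are distributions $\mu_\pm$ on $[1,U]$ with the same first $L-1$ moments and $\int u^{-1}d(\mu_+-\mu_-)\ge\zeta^L$.

As in [WY19], let $\nu_\pm$ be $u^{-1}\mu_\pm(du)$ with the missing mass placed at $0$. These distributions have mean $1$ and the same first $L$ moments. Their masses on $[1,U]$ differ by at least $\zeta^L=e^{-(1+o(1))t}$.

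Apply Lemma 4 with $b_0=1$. Draw $\lfloor(1-1/\ell)k\rfloor$ weights independently from $\tilde\nu_\pm$, and set the others to zero. With probability $1-o(1)$, we have $1-2/\ell\le Z\le1$, so every nonzero mass of $P_u$ is at least $1/k$. Also with probability $1-o(1)$, $S(P_u)$ is within $k^{-1/3}$ of its mean. Lemma 5 yields
$$R_S\ge(\tfrac12-o(1))\,e^{-(1+\delta+o(1))\tau}-k^{-1/3}.$$
Since $\tau=o(\ell)$ and $\tau$ is bounded away from zero, the claim follows. ∎

### 4.5 The $\ell_1$ problems

*Proof of Theorem 3 (lower bounds).* Take $\Lambda=\ell^3(1+\lambda)$, so that $U\to\infty$. Fix a $1$-Lipschitz function $f$ on $\mathbb R$ with $f(0)=0$, and let
$$\varphi(u)=\frac2t\,f\Big(\frac{t(u-1)}2\Big).$$
This function is $1$-Lipschitz, so $r_1+r_2\le k^{-\delta/4+o(1)}=o(1/\tau)$.

Put $Q(y)=\frac t2\,p((1+y/t)^2)$. For $|y|\le t(\sqrt U-1)=(1-o(1))2L$,
$$\Big|Q(y)-f\Big(y+\frac{y^2}{2t}\Big)\Big|\le\frac t2\Big(a+b\big(1+\tfrac yt\big)^2\Big).$$
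Lemma 1 gives $\liminf\frac t2E(\varphi)\ge\operatorname{dist}(f)$. By Lemma 6, the minimax absolute error for $\Phi_\varphi$ is at least $(2\operatorname{dist}(f)-o(1))/t$.

For (a), take $f(y)=|y|$. Then $\Phi_\varphi=V$, and $2/\tau=\sqrt{k/(n\ell)}$.

For (b), note that $\frac1k\sum_i\varphi(k\hat q_i)$ estimates $\Phi_\varphi(P)$ within $\sum_i|\hat q_i-p_{(i)}|$. Let $d=\pi/(1+\delta)$, and let $f(y)$ be the distance from $y$ to $2d\,\mathbb Z$. It suffices to show that $\operatorname{dist}(f)\ge d/2$.

If $G\in\mathcal B_1$ is bounded, then $(G(y)-d/2)\chi(\delta y/4)$ is $O(y^{-2})$ and has spectrum in $(-\pi/d,\pi/d)$. By Poisson summation, its alternating sum over $d\,\mathbb Z$ vanishes. Since $f(jd)-d/2=(-1)^{j+1}d/2$, we get
$$\sum_j(-1)^{j+1}(f-G)(jd)\,\chi(\delta jd/4)=\frac d2\sum_j\chi(\delta jd/4).$$
Hence $\|f-G\|_\infty\ge d/2$. ∎

## 5 Proofs for upper bounds

By (P2), we work in the Poisson experiment with $\lambda=(1-\delta)n/k$ and $u_i=kp_i$. Write $x_i=\sqrt{u_i}$, so that $\frac1k\sum_ix_i^2=1$. An approximant of an even function can be taken to be even, by symmetrization.

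### 5.1 Estimating bandlimited functions

**Lemma 7.** Let $G\in\mathcal B_{(1-\delta)\tau}$ be even and bounded on $\mathbb R$. Define $a_G$ by
$$e^\theta G\big(\sqrt{\theta/\lambda}\big)=\sum_{j\ge0}a_G(j)\frac{\theta^j}{j!},$$
and let $T_G=\frac1k\sum_ia_G(N_i)$. Then $a_G(0)=G(0)$ and $\mathbb E\,a_G(N_i)=G(x_i)$. Moreover, for $k\ge k_0(\delta)$,
$$\sup_j|a_G(j)|\le\|G\|_\infty k^{1/2-\delta/3},\qquad \operatorname{sd}(T_G)\le\|G\|_\infty k^{-\delta/3}.$$

*Proof.* Since $G$ is even, $G(\sqrt{\theta/\lambda})$ is entire in $\theta$. The first two claims follow from the definition of $a_G$.

Let $s=(1-\delta)\tau/\sqrt\lambda=2\sqrt{(1-\delta)\ell}$. By (F1), $|G(\sqrt{\theta/\lambda})|\le\|G\|_\infty e^{s|\operatorname{Im}\sqrt\theta|}$.

For $j\ge1$, apply Cauchy's formula on the circle $\theta=je^{i\alpha}$. Put $y=\sqrt j\,|\sin(\alpha/2)|$, so that $\operatorname{Re}\theta=j-2y^2$ by (1). Then
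$$\begin{aligned}
|a_G(j)|&\le\|G\|_\infty\frac{j!\,e^j}{j^j}\cdot\frac1\pi\int_0^\pi e^{sy-2y^2}\,d\alpha\\
&\overset{(a)}\le\|G\|_\infty\,e\sqrt j\,e^{s^2/8}\cdot\frac1\pi\int_0^\pi e^{-2(\sqrt j\alpha/\pi-s/4)_+^2}\,d\alpha\\
&\overset{(b)}\le\|G\|_\infty(s+2)\,e^{s^2/8}.
\end{aligned}$$
Here (a) uses $j!\le e\,j^{j+1/2}e^{-j}$, the identity $sy-2y^2=s^2/8-2(y-s/4)^2$, and $y\ge\sqrt j\alpha/\pi$. Step (b) uses $\int_0^\infty e^{-2(v-s/4)_+^2}dv=s/4+\sqrt{\pi/8}$.

Finally, $e^{s^2/8}=k^{(1-\delta)/2}$, and the counts are independent. ∎

### 5.2 Entropy and additive functionals

Lemma 7 requires a bounded function, so we first remove the growth of $u\log u$. Let $h(j)=j\sum_{r=1}^{j-1}1/r$ and $m=\log(1+\lambda)+\ell/2$, and define
$$T_0=\frac1{\lambda k}\sum_i\big(h(N_i)-mN_i\big)+m-\gamma-\log\lambda.$$

**Lemma 8.** We have
$$\mathbb ET_0=\frac1k\sum_i\Big(u_i\log u_i+\frac{g(\lambda u_i)}\lambda\Big),\qquad \operatorname{sd}(T_0)\le\frac{\ell/2+4}{\sqrt{\lambda k}}.$$

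*Proof.* For $N\sim\mathrm{Poi}(\theta)$,
$$\mathbb Eh(N)=\theta\,\mathbb E\sum_{r=1}^N\frac1r=\theta\int_0^1\frac{1-\mathbb E(1-v)^N}v\,dv=D(\theta).$$
The formula for the mean follows from (2) and $\frac1k\sum_iu_i=1$.

The Poisson Poincaré inequality, $\operatorname{Var}f(N)\le\theta\,\mathbb E(f(N+1)-f(N))^2$, gives
$$\lambda k\operatorname{Var}T_0\le\sum_ip_i\,\mathbb E\big(h(N_i+1)-h(N_i)-m\big)^2.$$
We bound the right side using three observations.

- For all $j\ge0$, $|h(j+1)-h(j)-\log(1+j)|\le2$.
- For $W=(1+N)/(1+\theta)$, we have $\mathbb E\log^2W\le\mathbb E(W+1/W-2)\le1$.
- The number $\log\frac{1+\lambda u_i}{1+\lambda}$ lies between $0$ and $\log u_i\le\ell$. Its distance from $\ell/2$ is therefore at most $\ell/2+(\log u_i)_-$. Also $\sum_ip_i(\log u_i)_-^2\le\max_{u\le1}u\log^2u\le1$.

Minkowski's inequality completes the proof. ∎

For admissible $\varphi$, put $F(x)=\varphi(x^2)$ and $\tilde F(x)=\varphi_0(x^2)-c\,g(\lambda x^2)/\lambda$. By Lemma 8,
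$$\Phi_\varphi(P)=c\,\mathbb ET_0+\frac1k\sum_i\tilde F(x_i). \tag{7}$$
By (2),
$$F(x)-\tilde F(x)=c\big[D(\lambda x^2)/\lambda-(\gamma+\log\lambda)x^2\big].$$
The third derivative of this function is $O(\sqrt\lambda)=O(\tau/\sqrt\ell)$. Given an even $G\in\mathcal B_t$ with $t\ge\tau/2$, let $\tilde G=G-(F-\tilde F)*\kappa_t\in\mathcal B_t$. By (F2),
$$|\tilde F-\tilde G|\le|F-G|+\frac{C}{\tau^2\sqrt\ell}. \tag{8}$$

*Proof of Theorem 1 (upper bound).* Take $c=1$, $\varphi_0=0$ and $t=(1-\delta)\tau$. By (3), we can choose $G$ with $\|F-G\|_\infty\le(4\beta_H+\delta)/t^2$. Estimate $\log k-H(P)$ by $T_0+T_{\tilde G}$.

By (7) and (8), the bias is at most $(4\beta_H+\delta+o(1))/t^2$ in absolute value. Since $\|\tilde F\|_\infty\le1/\lambda$, we have $\|\tilde G\|_\infty=O(\ell/\tau^2)$. Lemma 7 then gives $\operatorname{sd}(T_{\tilde G})=o(\tau^{-2})$. Hence, uniformly in $P$, the mean squared error is at most
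$$\Big(\frac{4\beta_H+\delta+o(1)}{(1-\delta)^2\tau^2}\Big)^2+\Big(\frac{\ell/2+4}{\sqrt{(1-\delta)n}}+o(\tau^{-2})\Big)^2.$$
Let $\delta\to0$. ∎

**Remark 2.** Let $e_L$ be the error of best uniform approximation of $x\log x$ on $[0,1]$ by polynomials of degree $L$. The limit of $L^2e_L$ exists by work of Ibragimov and is numerically about $0.227$; see [JVHW15]. This limit equals $\beta_H$.

To see this, take $n=\lfloor k^{3/2}\rfloor$ in Section 4.3. Then $U<1$, so $E(\varphi)=Ue_L$ and $t^2E(\varphi)=4L^2e_L$. Now (6), Lemma 6 and the upper bound just proved give $\beta_H\le\lim L^2e_L\le(1+\delta)^2\beta_H$ for every $\delta$.

*Proof of Theorem 4 (upper bound).* Let $t=2(1-2\delta)\sqrt\rho$. Choose $G\in\mathcal B_t$ with $|F-G|\le a+bx^2$ and $a+b\le A_t(\varphi)+\delta$. Put $G_1(x)=\tilde G(x)\chi(x/\ell)$.

For large $k$, $G_1\in\mathcal B_{(1-\delta)\tau}$. Since $1/\lambda=O(\ell)$, we have $\|G_1\|_\infty=O(\ell^2)$. Also, uniformly in $x$,
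$$(1-\chi(x/\ell))\,|\tilde F(x)|\le\min(1,x^2/\ell^2)\,|\varphi_0(x^2)|+\frac{|c|x^2}{\lambda\ell^2}=o(1)(1+x^2).$$
Together with (8), this gives $|\tilde F-G_1|\le a+bx^2+o(1)(1+x^2)$.

By (7), the estimator $cT_0+T_{G_1}$ has bias at most $a+b+o(1)$ in absolute value. Its variance tends to zero by Lemmas 7 and 8. Let $\delta\to0$ using Lemma 2(ii). The last assertion of the theorem is Lemma 2(iii). ∎

### 5.3 Support size

*Proof of Theorem 2 (upper bound).* Let $t=(1-2\delta)\tau$. We use a weighted Chebyshev function of the classical Bernstein–Szegő form:
$$W(x)=(1-v^2)\cos tv-2v\sin tv,\qquad v^2=x^2-1.$$
It is even in $v$, so it is an even entire function of $x$. Since $(v-x)(v+x)=-1$, the number $v$ is within $1$ of $x$ or of $-x$. Thus $W\in\mathcal B_t$.

For real $|x|\ge1$, we have $W(x)=\operatorname{Re}[(1+iv)^2e^{itv}]$, so $|W(x)|\le1+v^2=x^2$. For $|x|\le1$, writing $v=iy$ gives $W(x)=(1+y^2)\cosh ty+2y\sinh ty$. So on this interval $0\le W(x)\le W(0)=2e^t$.

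Put $G(x)=W(x)\chi(x/\ell)/(2e^t)$. For large $k$, $G\in\mathcal B_{(1-\delta)\tau}$ and $\|G\|_\infty\le\ell^2$. Also $G(0)=1$. Consider
$$\hat S=\frac1k\sum_i\big(1-a_G(N_i)\big).$$
Unseen symbols contribute zero, so $\hat S$ does not require knowledge of the support. Every symbol in the support has $x_i\ge1$. Therefore
$$|\mathbb E\hat S-S(P)|\le\frac1k\sum_{i:\,p_i>0}|G(x_i)|\le\frac{e^{-t}}2\cdot\frac1k\sum_ix_i^2=\frac{e^{-t}}2.$$
The support has at most $k$ symbols, so Lemma 7 gives $\operatorname{sd}(\hat S)\le\ell^2k^{-\delta/3}$. This is $o(e^{-t})$ because $\tau=o(\ell)$. Let $\delta\to0$. ∎

### 5.4 The $\ell_1$ problems

Let $t=(1-2\delta)\tau$. Here $t\to\infty$ and $t\le k^{o(1)}$.

*Proof of Theorem 3(a) (upper bound).* We have $V(P)=\frac1k\sum_iF(x_i)$ with $F(x)=2(1-x^2)_+$. The derivative of $F$ jumps by $4$ at each of $\pm1$.

Let $K(y)=|y|\chi(\sqrt t\,y)$. Its derivative jumps by $2$ at $0$, and $|K''|\le C\sqrt t$ elsewhere. Thus
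$$F_1(x)=F(x)-2K(x-1)-2K(x+1)$$
has a derivative that is Lipschitz with constant $O(\sqrt t)$.

Choose an even $B_*\in\mathcal B_1$ within $\beta_*+\delta$ of $|y|$, and define
$$G(x)=F_1*\kappa_t(x)+\frac2t\sum_\pm B_*(t(x\pm1))\,\chi(\sqrt t\,(x\pm1)).$$
Then $G$ is even, and it belongs to $\mathcal B_{t+2\sqrt t}\subset\mathcal B_{(1-\delta)\tau}$ for large $k$. One of $|x\pm1|$ is at least $1$, so the two cutoffs sum to at most $1+1/t$. By (F2),
$$\|F-G\|_\infty\le\frac{2(\beta_*+\delta)}t\Big(1+\frac1t\Big)+O(t^{-3/2}).$$
This bounds the bias of $T_G$. By Lemma 7, its standard deviation is $O(k^{-\delta/3})=o(1/\tau)$. Let $\delta\to0$. ∎

*Proof of Theorem 3(b) (upper bound).* We estimate the function $\Gamma(u)=\frac1k\#\{i:u_i>u\}$ in $L^1(0,\infty)$, and then convert the estimate into a vector.

With $B_1$ from (F3), put $B_0=\mathbf 1_{(0,\infty)}*\kappa$ and $B(y)=B_0(y)+(B_1-B_0)(y)\chi(\epsilon y)$. The error $\xi=B-\mathbf 1_{(0,\infty)}$ is a pointwise convex combination of the errors of $B_0$ and $B_1$, and the error of $B_0$ decays rapidly. For a small fixed $\epsilon\le\delta/2$, it follows that $B\in\mathcal B_{1+\delta}$ is bounded and
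$$\int|\xi|\le\frac\pi2+\delta,\qquad\int|y\,\xi(y)|\,dy<\infty.$$

**Small arguments.** For $0<v\le\ell$, set $\hat\Gamma(v^2)=T_{G_v}$, where
$$G_v(x)=B(t(x-v))+B(t(-x-v)).$$
This function is even, bounded uniformly in $v$, and belongs to $\mathcal B_{(1-\delta)\tau}$. For $x\ge0$, a change of variables gives
$$\int_0^\infty|G_v(x)-\mathbf 1\{x>v\}|\,2v\,dv\le\frac{2x}t\int|\xi|+\frac4{t^2}\int|y\,\xi(y)|\,dy.$$
By Cauchy–Schwarz, $\frac1k\sum_ix_i\le1$. So Lemma 7 yields
$$\mathbb E\int_0^{\ell^2}|\hat\Gamma-\Gamma|\,du\le\frac{\pi+2\delta}t+O(t^{-2})+O(\ell^2k^{-\delta/3}).$$

**Large arguments.** For $u>\ell^2$, set $\hat\Gamma(u)=\frac1k\#\{i:\hat u_i>u\}$, where $\hat u_i=N_i/\lambda$. Symbol $i$ contributes at most $\frac1k|\max(\hat u_i,\ell^2)-\max(u_i,\ell^2)|$ to the $L^1$ error.

Recall that $\operatorname{Var}\hat u_i=u_i/\lambda$. If $u_i\ge\ell^2/2$, the expected absolute difference is at most $\sqrt{u_i/\lambda}\le\sqrt2u_i/(\ell\sqrt\lambda)$. Otherwise it is at most $u_i/(2\lambda\ell^2)$, by the inequality $(y-d)_+\le y^2/(4d)$. Summing over $i$,
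$$\mathbb E\int_{\ell^2}^\infty|\hat\Gamma-\Gamma|\,du\le\frac{\sqrt2}{\ell\sqrt\lambda}+\frac1{2\lambda\ell^2}=o(1/\tau).$$

**Conversion.** Let $\vartheta$ be uniform on $(0,1)$, and put
$$\hat q_i=\frac1k\,\mathrm{Leb}\{u>0:\hat\Gamma(u)>(i-\vartheta)/k\}.$$
The same formula with $\Gamma$ in place of $\hat\Gamma$ gives $p_{(i)}$. Bound each difference of measures by the measure of the symmetric difference, and average over $\vartheta$. This gives
$$\mathbb E\sum_i|\hat q_i-p_{(i)}|\le\mathbb E\int_0^\infty|\hat\Gamma-\Gamma|\,du\le\frac{\pi+2\delta+o(1)}{(1-2\delta)\tau}.$$
Let $\delta\to0$, and note that $\pi/\tau=\frac\pi2\sqrt{k/(n\log k)}$. ∎

## References

- [Boa54] R. P. Boas. *Entire Functions*. Academic Press, 1954.
- [CL11] T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* 39, 2011.
- [CW26] J. Chen and Y. Wu. Sharp regret–Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070, 2026.
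- [GL95] R. D. Gill and B. Y. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1, 1995.
- [Gra03] P. Grassberger. Entropy estimates from insufficient samplings. arXiv:physics/0307138, 2003.
- [HJW18] Y. Han, J. Jiao and T. Weissman. Local moment matching: a unified methodology for symmetric functional estimation and distribution estimation under Wasserstein distance. *COLT*, 2018.
- [JHW18] J. Jiao, Y. Han and T. Weissman. Minimax estimation of the $L_1$ distance. *IEEE Trans. Inform. Theory* 64, 2018.
- [JVHW15] J. Jiao, K. Venkat, Y. Han and T. Weissman. Minimax estimation of functionals of discrete distributions. *IEEE Trans. Inform. Theory* 61, 2015.
- [KPT26] B. Kang, Y. Polyanskiy and A. Teh. Function estimation in the empirical Bayes setting. arXiv:2601.18689, 2026.
- [LNS99] O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 1999.
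- [Lub07] D. S. Lubinsky. On the Bernstein constants of polynomial approximation. *Constr. Approx.* 25, 2007.
- [MWY25] Y. Ma, Y. Wu and P. Yang. On the best approximation by finite Gaussian mixtures. *IEEE Trans. Inform. Theory*, 2025.
- [PSW17] Y. Polyanskiy, A. T. Suresh and Y. Wu. Sample complexity of population recovery. *COLT*, 2017.
- [PW19] Y. Polyanskiy and Y. Wu. Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616, 2019.
- [Tim63] A. F. Timan. *Theory of Approximation of Functions of a Real Variable*. Pergamon, 1963.
- [Tre13] L. N. Trefethen. *Approximation Theory and Approximation Practice*. SIAM, 2013.
- [Vaa85] J. D. Vaaler. Some extremal functions in Fourier analysis. *Bull. Amer. Math. Soc.* 12, 1985.
- [VC85] R. S. Varga and A. J. Carpenter. On the Bernstein conjecture in approximation theory. *Constr. Approx.* 1, 1985.
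- [VV11a] G. Valiant and P. Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. *STOC*, 2011.
- [VV11b] G. Valiant and P. Valiant. The power of linear estimators. *FOCS*, 2011.
- [WY16] Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. *IEEE Trans. Inform. Theory* 62, 2016.
- [WY19] Y. Wu and P. Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.* 47, 2019.
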